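\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Oun}{\mathcal{O}(1)}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{hypothesis}{Hypothesis}[section]

\begin{document}

\begin{center}
{\Large{\bf Geometric Consequences of Devroye Inequality.\\
Young Towers for Hyperbolic SRB Measures}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{abstract}
Devroye inequality, and its moment and Gaussian versions, are known for
dynamical systems modelled by a Young tower. We prove the converse.
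Let $\mu$ be an ergodic hyperbolic SRB measure of a $C^{1+\beta}$
diffeomorphism of a compact manifold of any dimension. Then $\mu$ satisfies
Devroye inequality if and only if it is modelled by an aperiodic Young tower
with square-integrable return time. It satisfies the Gaussian inequality if and
only if the tower can be chosen with exponential tail, and the moment
inequality of order $p>2$ if and only if the tail can be chosen
$\mathcal{O}(n^{-1-p/2})$. Polynomial decay of functional correlations is
characterized in the same way. No dominated splitting and no control of
tangencies is assumed. The main step is a finite-time form of Ruelle's
inequality, which turns concentration into a large deviation bound for Lyapunov
exponents.

\bigskip

\noindent {\bf Keywords}. Concentration inequalities, SRB measure, Young tower,
shadowing, finite-time Lyapunov exponents, Pesin block.
\end{abstract}

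\newpage

\tableofcontents

\section{Introduction and set-up}

Suppose we observe a piece of orbit $x,f(x),\ldots,f^{n-1}(x)$ of a chaotic
system and compute some quantity $K$ from it. A concentration inequality bounds
the fluctuations of $K$ in terms of its sensitivity to each observation,
however complicated $K$ may be. Chazottes, Collet and Schmitt \cite{CCS2} showed
how much can be deduced from the simplest such bound, Devroye inequality for the
variance. Their applications range from spectral estimation to shadowing and
the almost-sure central limit theorem.

That paper takes the inequality as a hypothesis, and its examples are the
systems modelled by the towers of L.-S. Young \cite{young,young2}. For towers
with exponential tail the inequality was proved in \cite{CCS1}. Chazottes and
Gou\"ezel \cite{CG} then obtained Gaussian concentration for these towers, and
Devroye inequality as soon as the return time is square-integrable. The optimal
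moment bounds for polynomial tails are due to Gou\"ezel and Melbourne \cite{GM}.
These are sufficient conditions. They do not say which non-uniformly hyperbolic
systems satisfy a concentration inequality, or whether the tower is more than a
device of the proof.

We answer both questions for hyperbolic SRB measures of diffeomorphisms. Each of
the three sufficient conditions is also necessary (Theorem \ref{main}). A
statistical property of orbits, whose statement involves neither derivatives
nor invariant manifolds, therefore forces a Young tower to exist and determines
its tail. It follows that Devroye inequality implies the central limit theorem,
which is a separate assumption in \cite{CCS2}, and that Gaussian concentration
implies exponential decay of correlations.

Let us describe the closest earlier results. Climenhaga, Luzzatto and Pesin
\cite{CLP} proved that SRB measures of surface diffeomorphisms lift to Young
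towers, and the Markov partitions of Sarig \cite{sarig} and Ben Ovadia \cite{BO}
give towers in any dimension. These constructions give no information on the
return time beyond its integrability. Buzzi, Crovisier and Sarig \cite{BCS}
obtain exponential tails under their strong positive recurrence condition. They
prove this condition for the measures of maximal entropy of $C^\infty$ surface
diffeomorphisms with positive entropy, while for SRB measures it is in general
an assumption. Tails were deduced from statistical hypotheses by Alves, Freitas,
Luzzatto and Vaienti \cite{AFLV} for non-uniformly expanding maps, and by Alves
and Matias \cite{AM} for partially hyperbolic systems. For irreducible aperiodic
Markov chains, Dedecker and Gou\"ezel \cite{DG} proved that Gaussian
concentration is equivalent to geometric ergodicity.

The new difficulty for a general diffeomorphism is that stable and unstable
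directions may be almost tangent, as they are for H\'enon maps. One near-tangency
can cancel a long stretch of expansion without affecting any time-average, so
large deviation bounds for observables do not detect it. We show that the orbits
which lose expansion can be covered by exponentially fewer dynamical balls than
typical orbits. Concentration forces such a set to be small; this last idea is
due to Marton and Shields \cite{MS} for finite-valued processes. A second
argument, valid for any bounded stationary process, is needed to reach the exact
threshold for Devroye inequality.

\bigskip

The following assumption is in force throughout the paper.

\begin{hypothesis}\label{hyp}
The map $f$ is a $C^{1+\beta}$ diffeomorphism ($0<\beta\le1$) of a closed
Riemannian manifold $M$ of dimension $d$. The probability measure $\mu$ is
invariant and ergodic, its Lyapunov exponents satisfy
$$
\lambda_1\ge\cdots\ge\lambda_u>0>\lambda_{u+1}\ge\cdots\ge\lambda_d
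$$
for some $1\le u<d$, and its conditional measures on unstable manifolds are
absolutely continuous.
\end{hypothesis}

On a surface this holds for every ergodic SRB measure, by Ruelle's inequality.
In particular it covers such measures of H\'enon diffeomorphisms for all
parameter values, since the restriction of a H\'enon diffeomorphism to a large
disc extends to the sphere.

We normalize the distance so that $M$ has diameter at most $1$. We write
$$
h_j=\lambda_1+\cdots+\lambda_j\,,\quad h_0=0\,,\quad h=h_u\,,\quad
\lambda=\min(\lambda_u,-\lambda_{u+1})\,,
$$
so that
\begin{equation}\label{gap}
h_j\le h-\lambda|j-u|\qquad(0\le j\le d)\,.
\end{equation}
By the entropy formula for SRB measures \cite{LS}, $h$ is the entropy of $\mu$.
An integer is called dyadic if it is a power of $2$.

Fix $\eta\in]0,1]$. For a real function $K(x_0,\ldots,x_{n-1})$ on $M^n$, let
$L_j$ be its $\eta$-H\"older constant in the variable $x_j$, uniformly in the
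other variables. Expectations and probabilities involving $K$ always refer to
$K(x,f(x),\ldots,f^{n-1}(x))$, with $x$ distributed according to $\mu$.

\begin{definition}
The system satisfies Devroye inequality, the moment inequality of order $p$, or
the Gaussian inequality, if there is a constant $D$ such that for all $n$ and
all $K$ we have, respectively,
$$
\var(K)\le D\sum_jL_j^2\,,\qquad
\E|K-\E K|^p\le D\Big(\sum_jL_j^2\Big)^{p/2},\qquad
\E\, e^{K-\E K}\le e^{D\sum_jL_j^2}\,.
$$
\end{definition}

Each inequality for some $\eta$ implies the same inequality for $\eta=1$.
Except in Theorem \ref{main} and Appendix \ref{twosided}, the $L_j$ are
therefore taken to be Lipschitz constants.

\begin{definition}
The concentration function of the system is
$$
\alpha_n(\delta)=\sup\Big\{\mu\big(|K-\E K|\ge\delta\big)\ :\
K:M^n\to{\mathbb R},\ \ \max_jL_j\le 1/n\Big\}\,.
$$
\end{definition}

We shall also consider the following form of decay of multiple correlations,
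taken from \cite{lep,FV}.

\begin{definition}
Functional correlations decay at rate $n^{-\gamma}$ if there is a constant $C$
such that for all $0<i<q$, all $n_0<\cdots<n_{q-1}$ and all $K$ on $M^q$,
\begin{multline*}
\Big|\int K(f^{n_0}x,\ldots,f^{n_{q-1}}x)\,d\mu(x)\\
-\iint K(f^{n_0}x,\ldots,f^{n_{i-1}}x,f^{n_i}y,\ldots,f^{n_{q-1}}y)\,d\mu(x)\,d\mu(y)\Big|
\le C\ \frac{\|K\|_\infty+\sum_jL_j}{(n_i-n_{i-1})^{\gamma}}\,\cdot
\end{multline*}
\end{definition}

\section{Young towers}

A measurable set $Q$ has a {\em hyperbolic product structure} if there are two
families $\Gamma^s$ and $\Gamma^u$ of discs, of dimensions $d-u$ and $u$, with the
following properties.
\begin{itemize}
\item The discs of one family are pairwise disjoint. In a common chart they are
graphs of maps whose derivatives have uniformly bounded H\"older norms.
\item Each disc of $\Gamma^s$ meets each disc of $\Gamma^u$ transversally at a
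single point, and $Q$ is the set of these points.
\item For some $C>0$ and $\theta<1$, we have
$\dist(f^nx,f^ny)\le C\theta^n\dist(x,y)$ if $n\ge0$ and $x,y$ lie in one disc of
$\Gamma^s$. The same holds for $f^{-n}$ and $\Gamma^u$.
\end{itemize}
We write $\gamma^s(x)$ and $\gamma^u(x)$ for the discs through $x\in Q$, and call
their intersections with $Q$ the stable and unstable fibres of $x$. An $s$-subset
is a measurable union of stable fibres, and a $u$-subset is a measurable union of
unstable fibres. We denote by $m_\gamma$ the Riemannian volume on
$\gamma\in\Gamma^u$. For $x\in Q$ and $n\in\Z$, we denote by $J(f^nx)$ the
Jacobian of $Df$ restricted to $Df^n(T_x\gamma^u(x))$.

\begin{definition}\label{tower}
The measure $\mu$ is modelled by a Young tower if there are a set $\Lambda$ with a
hyperbolic product structure, disjoint $s$-subsets $\Lambda_i$, and a return time
$R$, equal to an integer $R_i\ge1$ on $\Lambda_i$, such that the following holds.
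\begin{itemize}
\item[\textup{(Y1)}] For all $\gamma\in\Gamma^u$, $m_\gamma(\Lambda)>0$ and
$m_\gamma(\Lambda\setminus\bigcup_i\Lambda_i)=0$.
\item[\textup{(Y2)}] The set $f^{R_i}\Lambda_i$ is a $u$-subset, and for
$x\in\Lambda_i$
$$
f^{R_i}(\gamma^s(x)\cap\Lambda)\subset\gamma^s(f^{R_i}x)\,,\qquad
f^{R_i}(\gamma^u(x)\cap\Lambda_i)=\gamma^u(f^{R_i}x)\cap\Lambda\,.
$$
\item[\textup{(Y3)}] For some $C>0$ and $\theta<1$,
$|\log J(f^nx)-\log J(f^ny)|\le C\theta^{|n|}$ if $n\ge0$ and $x,y$ lie in one
stable fibre, or if $n\le0$ and they lie in one unstable fibre.
\item[\textup{(Y4)}] The stable holonomy $\Theta$ between two unstable fibres is
absolutely continuous, with Jacobian $\prod_{n\ge0}J(f^nx)/J(f^n\Theta x)$.
\item[\textup{(Y5)}] We have $\mu=\sum_{j\ge0}f^j_*(\nu|_{\{R>j\}})$ for an
$f^R$-invariant measure $\nu$ on $\Lambda$ whose conditional measures on unstable
fibres have densities bounded away from zero and infinity.
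\end{itemize}
The tower is aperiodic if $\gcd\{R_i\}=1$.
\end{definition}

This is the structure of \cite{young}, except that $\Lambda$ need not be compact
and that (Y2) is stated for fibres instead of discs. Neither point affects the
tower map or its quotient along stable fibres, on which the statistical theory
rests. We write $m=m_\gamma$. By (Y3) and (Y4), changing $\gamma$ changes
$m(R>n)$ by a bounded factor.

We can now state our main result.

\begin{theorem}\label{main}
Assume Hypothesis \ref{hyp}, and let $\eta\in]0,1]$, $p>2$ and $\gamma>0$. In each
of the four groups below, the three properties are equivalent. Property
\textup{(ii)} is required for every $\delta>0$, with constants depending on
$\delta$. Property \textup{(iii)} means that $\mu$ is modelled by an aperiodic
Young tower with the stated return time.
\begin{itemize}
\item[\textup{(a)}]
\textup{(i)} Devroye inequality holds;\\
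\textup{(ii)} $\sum_j2^j\alpha_{2^j}(\delta)<\infty$;\\
\textup{(iii)} $\int R^2\,dm<\infty$.
\item[\textup{(b)}]
\textup{(i)} The moment inequality of order $p$ holds;\\
\textup{(ii)} $\alpha_n(\delta)=\mathcal{O}(n^{-p/2})$;\\
\textup{(iii)} $m(R>n)=\mathcal{O}(n^{-1-p/2})$.
\item[\textup{(c)}]
\textup{(i)} The Gaussian inequality holds;\\
\textup{(ii)} $\alpha_n(\delta)$ decays exponentially in $n$;\\
\textup{(iii)} $m(R>n)$ decays exponentially in $n$.
\item[\textup{(d)}]
\textup{(i)} Functional correlations decay at rate $n^{-\gamma}$;\\
\textup{(ii)} $\alpha_n(\delta)=\mathcal{O}(n^{-\gamma})$;\\
\textup{(iii)} $m(R>n)=\mathcal{O}(n^{-1-\gamma})$.
\end{itemize}
\end{theorem}

The implications (iii)$\Rightarrow$(i) are those of \cite{CG,GM,FV}. Our
contribution is (i)$\Rightarrow$(ii)$\Rightarrow$(iii). The second of these steps
comes from a single estimate, which needs no statistical assumption.

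\begin{theorem}\label{tail}
Assume Hypothesis \ref{hyp}. Then $\mu$ is modelled by a Young tower, in which $R$
is the first return time to $\Lambda$, such that for some positive constants
$C$, $c$, $\delta$ and all dyadic $n$
$$
m(R>n)\le\frac{C}{n}\Big(e^{-cn}+\sum_{j=0}^\infty\alpha_{2^jn}(\delta)\Big)\,.
$$
\end{theorem}

\noindent{\bf Remark}. The base $\Lambda$ is any element of positive measure of
the Markov partition of \cite{sarig,BO}. If some aperiodic tower for $\mu$ has
one of the tails listed in Theorem \ref{main}, then this first-return tower has
it too.

\bigskip

Theorem \ref{tail} is proved in Sections \ref{shadow} to \ref{return}, and Theorem
\ref{main} in Sections \ref{variance} to \ref{end}.

\section{Shadowing and entropy}\label{shadow}

The average distance between two orbits is
$$
\dist_N(x,y)=\frac1N\sum_{j=0}^{N-1}\dist(f^jx,f^jy)\,.
$$
For a non-empty set $E$, the function $\mathcal{Z}_E(x)=\inf_{y\in E}\dist_N(x,y)$
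is the shadowing observable of \cite{CCS2}. It comes from a function on $M^N$
with $L_j\le1/N$, and it vanishes on $E$. Hence
\begin{equation}\label{ZE}
\E(\mathcal{Z}_E)\ge\delta\quad\Longrightarrow\quad\mu(E)\le\alpha_N(\delta)\,.
\end{equation}
The next proposition adapts the argument of \cite{MS} to our setting.

\begin{proposition}\label{low}
For every $c>0$ there is $\delta>0$ such that the following holds for all large
$N$. If a Borel set $E$ can be covered by at most $e^{(h-c)N}$ sets of
$\dist_N$-diameter at most $\delta$, then $\mu(E)\le\alpha_N(\delta)$.
\end{proposition}

\begin{proof}
Take a finite partition $\mathcal{P}$ with $\mu$-null boundaries and with entropy
$h_\mu(f,\mathcal{P})>h-c/4$. Choose $b>0$ so small that a Hamming ball of radius
$2bN$ in $\mathcal{P}^N$ has at most $e^{cN/4}$ elements for large $N$. Choose
$s>0$ such that the set $U$ of points whose open $s$-ball meets two elements of
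$\mathcal{P}$ has measure less than $b$. Put $\delta=bs/5$.

Let $A_N$ be the set of points which visit $U$ at most $bN$ times before time
$N$, and whose atom in $\bigvee_{0\le j<N}f^{-j}\mathcal{P}$ has measure at most
$e^{-(h-c/2)N}$. By the theorems of Birkhoff and Shannon--McMillan,
$\mu(A_N)\to1$.

If $x\in A_N$ and $\dist_N(x,y)\le5\delta$, the two orbits are at distance at
least $s$ at most $bN$ times. Their $\mathcal{P}$-names thus differ in at most
$2bN$ places. A set of diameter $5\delta$ therefore meets at most $e^{cN/4}$ atoms
at points of $A_N$. The set $\{\mathcal{Z}_E<2\delta\}$ is covered by
$e^{(h-c)N}$ such sets, so its measure is at most $\mu(A_N^c)+e^{-cN/4}$. This is
less than $1/2$ for large $N$, and (\ref{ZE}) applies.
\end{proof}

\section{Finite-time Lyapunov exponents}\label{lyap}

For an interval of integers $I=[t,t+n[$ and $0\le j\le d$, we set $|I|=n$ and
$$
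\ell_j(x,I)=\log\big\|\wedge^jDf^{n}(f^tx)\big\|\,,\qquad\ell_0=0\,.
$$
Thus $e^{\ell_j}$ is the product of the $j$ largest singular values. The function
$\ell_j$ is subadditive in $I$, and $\ell_d$ is additive. We fix $B>0$ with
$\|Df^{\pm1}\|\le e^B$.

Upper deviations of $\ell_j$ reduce to those of time-averages, by subadditivity.
Lower deviations do not, and they are the subject of this section.

\begin{theorem}\label{LDT}
There is a dyadic integer $L$ with the following property. For every $a>0$ there
is $\delta>0$ such that for all large dyadic $n$
$$
\mu\big\{x\ :\ \ell_u(x,[0,n[)<(h-a)n\big\}\le2\,\alpha_{Ln}(\delta)\,.
$$
\end{theorem}

The proof uses two lemmas.

\begin{lemma}\label{control}
For every $b>0$ there are a Lipschitz function $g\ge0$ with $\int g\,d\mu<b$ and a
constant $C_g>0$ such that, with $G(x,I)=\sum_{t\in I}g(f^tx)$, we have for all
$x$, $I$ and $j$
\begin{equation}\label{upper}
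\ell_j(x,I)\le h_j|I|+G(x,I)+C_g\,,\qquad
\ell_d(x,I)\ge h_d|I|-G(x,I)-C_g\,.
\end{equation}
Moreover there is $\delta>0$ such that for all non-empty $I$
\begin{equation}\label{birk}
\mu\big\{x\ :\ G(x,I)>2b|I|\big\}\le\alpha_{|I|}(\delta)\,.
\end{equation}
\end{lemma}

\begin{proof}
By the theorems of Kingman and Oseledets, the continuous function
$\sum_j|k^{-1}\ell_j(\cdot,[0,k[)-h_j|$ has integral less than $b$ for some $k$.
Let $g$ be a slightly larger Lipschitz function. For each residue modulo $k$, cut
$I$ into intervals $[t,t+k[$ with $t$ in this residue class, and two end pieces of
length less than $k$. Applying subadditivity and averaging over the residues, we
get
$$
\ell_j(x,I)\le\frac1k\sum_{t\in I}\ell_j(x,[t,t+k[)+3kdB\,.
$$
The same holds for $-\ell_d$, and (\ref{upper}) follows. The bound (\ref{birk})
is the definition of $\alpha_{|I|}$ applied to a constant multiple of $G/|I|$.
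\end{proof}

\begin{lemma}\label{step}
There are constants $C_1,C_2\ge1$ with the following property. Let $k\ge1$,
$r\le e^{-C_1k}$ and $re^{-\lambda k}\le r'\le re^{\lambda k}$. Let $Y$ be a set of
diameter at most $r$, and let $y\in Y$. Then $f^iY$ has diameter at most $e^{-k}$
for $0\le i\le k$, and $f^kY$ can be split into at most
$$
C_2\max_{0\le j\le d}\ \big\|\wedge^jDf^k(y)\big\|\,(r/r')^j
$$
sets of diameter at most $r'$.
\end{lemma}

\begin{proof}
The diameter of $f^iY$ is at most $e^{(B-C_1)k}$. For large $C_1$ this proves the
first claim, and allows us to work in exponential charts along the orbit of $y$,
on balls where these charts are $2$-Lipschitz. Let $v_i$ represent the $i$-th
iterate of a point of $Y$. Then $|v_i|\le e^{Bi}r$, and
$|v_{i+1}-Df(f^iy)v_i|\le H|v_i|^{1+\beta}$ for a constant $H$. Therefore
$$
|v_k-Df^k(y)v_0|\le kHe^{2Bk}r^{1+\beta}\le re^{-\lambda k}\le r'
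$$
if $C_1$ is large. Let $\sigma_1\ge\cdots\ge\sigma_d$ be the singular values of
$Df^k(y)$. The vector $v_k$ lies in a box with half-sides $\sigma_ir+r'$. This box
is covered by $\Oun\prod_i\max(1,\sigma_ir/r')$ cubes of diameter $r'/2$. The
product equals the maximum in the statement.
\end{proof}

The lemma is the counting step in the proof of Ruelle's inequality
\cite{ruelle}. To use it over a time $n$ we need a resolution $e^{-C_1n}$.
Covering $M$ at this resolution takes about $e^{dC_1n}$ sets, which outweighs the
gain $e^{-an}$ we hope for. We shall instead refine the resolution gradually
before the critical interval, and coarsen it gradually afterwards. By
hyperbolicity, the cost of the first operation is exactly recovered in the
second.

\begin{proof}[Proof of Theorem \ref{LDT}]
Let $L\ge1+2C_1/\lambda$ be dyadic. We may assume $a\le\lambda$. Choose a dyadic
$p\ge2$ with $dC_1/p\le a/4$, and put $q=(L-1)p/2$. Then choose $b>0$ with
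$2bL(2q+1)\le a/4$, and let $g$ be given by Lemma \ref{control}. For dyadic
$n\ge p$ we set
$$
k=n/p\,,\qquad N=Ln=2qk+n\,,\qquad I_*=[qk,qk+n[\,,
$$
$$
E=\big\{x\ :\ \ell_u(x,I_*)<(h-a)n\,,\ \ G(x,[0,N[)\le2bN\big\}\,.
$$
By (\ref{birk}) and the invariance of $\mu$, it is enough to prove
$\mu(E)\le\alpha_N(\delta)$. With $\omega=2bN+C_g$, every $x\in E$ satisfies
\begin{equation}\label{tame}
\ell_j(x,I)\le h_j|I|+\omega\qquad\text{for all $j$ and all }I\subset[0,N[\,.
\end{equation}

We first split $E$ into $\Oun\,e^{dC_1k}$ pieces of diameter at most
$e^{-C_1k}$. We then go from time $0$ to time $N$ in $2q+1$ steps. At the
beginning of a step, the current image of each piece has diameter at most some
$r$. We split the piece by Lemma \ref{step}, taking for $y$ the current image of
one of its points. The images of the new pieces at the end of the step have
diameter at most $r'$.

The first $q$ steps have length $k$, and we take $r'=re^{-\lambda k}$. By
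(\ref{gap}), $h_j+j\lambda\le h+u\lambda$ for all $j$. By (\ref{tame}), each of
these steps multiplies the number of pieces by at most
$$
C_2\,e^{(h+u\lambda)k+\omega}\,.
$$

The next step covers $I_*$, and we take $r'=r$. At this stage
$r\le e^{-\lambda qk}\le e^{-C_1n}$ by the choice of $L$, so the lemma applies
with $n$ in place of $k$. For $j\ne u$ we have $h_j\le h-\lambda\le h-a$, and for
$j=u$ we use the definition of $E$. The factor is at most
$$
C_2\,e^{(h-a)n+\omega}\,.
$$

The last $q$ steps have length $k$, and we take $r'=re^{\lambda k}$. The
resolution returns to $e^{-C_1k}$ and never exceeds this value. By (\ref{gap}),
$h_j-j\lambda\le h-u\lambda$ for all $j$, so each factor is at most
$$
C_2\,e^{(h-u\lambda)k+\omega}\,.
$$

The terms $\pm u\lambda k$ cancel. The logarithm of the final number of pieces is
at most
$$
hN-an+\frac{dC_1n}{p}+2bN(2q+1)+\Oun\le hN-\frac{an}{2}+\Oun\,.
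$$
Each piece has $\dist_N$-diameter at most $e^{-k}$, which tends to zero with
$1/n$. Proposition \ref{low}, with $c=a/(3L)$, completes the proof.
\end{proof}

\section{Visits to a Pesin block}\label{pesin}

Let $E^s\oplus E^u$ be the Oseledets splitting. Following \cite{BCS}, a set $P$ is
a {\em $(\chi,\epsilon)$-Pesin block} if there is a constant $C$ such that for
all $x\in P$, $t\in\Z$ and $k\ge0$
$$
\max\Big(\big\|Df^k|_{E^s(f^tx)}\big\|,\ \big\|Df^{-k}|_{E^u(f^tx)}\big\|\Big)
\le Ce^{-\chi k+\epsilon|t|}\,.
$$

\begin{theorem}\label{visits}
For every $\epsilon_0>0$ there are a $(\lambda/2,\epsilon_0)$-Pesin block $P$ and
$\delta>0$ such that for all large dyadic $n$
$$
\mu\Big\{x\ :\ \#\{0\le t<n:f^tx\in P\}<\frac n2\Big\}
\le3\sum_{j=2}^\infty\alpha_{2^jn}(\delta)\,.
$$
\end{theorem}

\begin{proof}
We work on the invariant set of full measure where Oseledets' theorem holds. Let
$\epsilon=\min(\epsilon_0,\lambda/2)/10$, and take $g$ from Lemma \ref{control}
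with $b=\epsilon/480$. We define the defect of an interval by
$$
\Delta(x,I)=h|I|+2G(x,I)+C_g-\ell_u(x,I)\,.
$$
By (\ref{upper}), $\Delta\ge G\ge0$. If $I_1,\ldots,I_r$ are disjoint
subintervals of $I$, then
\begin{equation}\label{super}
\Delta(x,I)\ge\sum_{i=1}^r\big(\Delta(x,I_i)-2C_g\big)\,.
\end{equation}
This follows from the subadditivity of $\ell_u$, with (\ref{upper}) applied to the
$r+1$ complementary intervals. We set
$$
P=\big\{x\ :\ \Delta(x,[-k,k[)\le\epsilon k+2C_g\ \text{ for all }k\ge1\big\}\,.
$$

We first show that $P$ is a Pesin block. Let $x\in P$, $t\in\Z$, $n\ge1$, and put
$w_n=\epsilon(|t|+n)+3C_g$. An interval $I\subset[t-n,t+n[$ is contained in
$[-k,k[$ for $k=|t|+n$. Hence $G(x,I)\le\epsilon k+2C_g$, and
$\Delta(x,I)\le\epsilon k+4C_g$ by (\ref{super}). It follows that
$$
\ell_j(x,I)\le h_j|I|+w_n\quad\text{for all }j\,,\qquad
\ell_j(x,I)\ge h_j|I|-w_n\quad\text{for }j\in\{u,d\}\,.
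$$
Lemma \ref{matrices} in Appendix \ref{products} then gives
$$
\big\|Df^k|_{E^s(f^tx)}\big\|\le\Oun\,e^{5\epsilon|t|}e^{-(\lambda-5\epsilon)k}
\qquad(k\ge0)\,.
$$
Here we used the part of Oseledets' theorem which says that $E^s$ is the limit of
the spans of the last $d-u$ right singular vectors of $Df^n$. Since
$\|\wedge^jA^{-1}\|=\|\wedge^{d-j}A\|/|\det A|$, the hypotheses of the lemma also
hold for $f^{-1}$, with $d-u$ in place of $u$ and $2w_n$ in place of $w_n$. This
gives the bound for $Df^{-k}$ on $E^u(f^tx)$, with $10\epsilon$ in place of
$5\epsilon$. Thus $P$ is a $(\lambda/2,\epsilon_0)$-Pesin block.

We now count visits. Let
$$
D_n=\big\{x\ :\ \Delta(x,[-n,n[)>\epsilon n/24\big\}\,,
$$
and assume that $x\notin D_{2^jn}$ for all $j\ge1$. Call $t\in[0,n[$ bad if
$f^tx\notin P$. For a bad $t$ there is an interval $I_t=[t-k,t+k[$ with
$$
\Delta(x,I_t)-2C_g>\epsilon k=\epsilon|I_t|/2\,.
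$$
If $k>n$, choose $N=2^jn$ with $2k\le N<4k$. Then $I_t\subset[-N,N[$, and
(\ref{super}) gives $x\in D_N$, which is excluded. Therefore
$I_t\subset[-2n,2n[$ for every bad $t$. By Vitali's covering lemma, a disjoint
subfamily of the $I_t$ has total length at least a third of the number of bad
times. Using (\ref{super}) again,
$$
\frac\epsilon6\ \#\{\text{bad times}\}\le\Delta(x,[-2n,2n[)\le\frac{\epsilon n}{12}\,\cdot
$$
So there are at most $n/2$ bad times.

It remains to estimate $\mu(D_n)$. Let $I=[-n,n[$. If $G(x,I)\le2b|I|$ and
$\ell_u(x,I)\ge(h-b)|I|$, then $\Delta(x,I)\le10bn+C_g$, and so $x\notin D_n$ for
large $n$. By (\ref{birk}) and Theorem \ref{LDT}, there is $\delta>0$ such that
$$
\mu(D_n)\le\alpha_{2n}(\delta)+2\alpha_{2Ln}(\delta)
$$
for all large dyadic $n$. We conclude by summing this bound over $2^jn$, $j\ge1$.
\end{proof}

\section{Return times}\label{return}

In this section we prove Theorem \ref{tail}. We use the Markov partition
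constructed by Sarig \cite{sarig} for surfaces and by Ben Ovadia \cite{BO} in
any dimension (see also \cite{ALP}). The properties we need are the following.

\begin{theorem}[\cite{sarig,BO,BCS}]\label{markov}
Let $0<\chi<\lambda$. There are constants $\epsilon_0>0$, $C>0$, $\theta<1$ and a
countable family $\mathcal{R}$ of disjoint Borel sets, called rectangles, whose
union is invariant and has full measure, such that the following holds.
\begin{itemize}
\item[\textup{(M1)}] Each rectangle has a hyperbolic product structure.
\item[\textup{(M2)}] The map $f$ sends the stable fibre of $x$ into the stable
fibre of $fx$, and $f^{-1}$ sends the unstable fibre of $x$ into the unstable
fibre of $f^{-1}x$.
\item[\textup{(M3)}] The field $T_x\gamma^u(x)$ is $Df$-invariant. If $f^jx$ and
$f^jy$ lie in the same rectangle for each $|j|\le n$, then the distance from $x$
to $y$, and that from $T_x\gamma^u(x)$ to $T_y\gamma^u(y)$, are at most
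$C\theta^n$.
\item[\textup{(M4)}] Every $(\chi,\epsilon_0)$-Pesin block is covered, up to a
null set, by finitely many rectangles.
\end{itemize}
\end{theorem}

The construction is to be applied with a hyperbolicity parameter smaller than
$\chi$. Property (M4) is part of the bornological property of \cite{BCS}. It
expresses that the chart sizes are bounded below on a Pesin block, that only
finitely many charts of the construction exceed a given size, and that each of
them carries finitely many rectangles.

We also use two classical facts of Pesin theory.
\begin{itemize}
\item[(AC)] The holonomy between two transversals, along stable manifolds of
Lyapunov regular points, is absolutely continuous. Its Jacobian is the product,
over all forward iterates, of the ratios of the Jacobians of $f$ along the images
of the two transversals \cite{BP}.
\item[(SRB)] There is a measurable partition $\zeta$, subordinate to the unstable
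manifolds, such that for almost every $x$ the atom $(f^n\zeta)(x)$ contains any
given compact subset of $W^u(x)$ when $n$ is large. The conditional measure of
$\mu$ on this atom has a density proportional to
$y\mapsto\prod_{k\ge1}J(f^{-k}x)/J(f^{-k}y)$, where $J$ is the Jacobian of $f$
along unstable manifolds \cite{LS,led,BP}.
\end{itemize}

We take $\chi=\lambda/2$. From each rectangle we remove the points which do not
lie on the global stable manifold of a Lyapunov regular point with exponents
$\lambda_1,\ldots,\lambda_d$. The removed set is invariant and null, and it is a
union of stable fibres. Hence (M1)--(M4) are preserved.

The next lemma is essentially known. We include the proof because we need the
uniform bounds.

\begin{lemma}\label{first}
Let $Q$ be a rectangle of positive measure. There is a constant $C_Q$ such that
for every $s$-subset $A$ of $Q$, every $\gamma\in\Gamma^u$ and almost every
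$x\in Q$, the three numbers
$$
\mu(A)\,,\qquad m_\gamma(A)\,,\qquad
\mu\Big(A\ \Big|\ \bigvee_{j\ge0}f^j\mathcal{R}\Big)(x)
$$
agree up to a factor $C_Q$. Moreover, $Q$ with its first return time defines a
Young tower which models $\mu$.
\end{lemma}

\begin{proof}
By (M2), two points of one unstable fibre have the same $\mathcal{R}$-itinerary
at all times $j\le0$. Conversely, suppose that $x,y\in Q$ have this property. The
point $\gamma^u(x)\cap\gamma^s(y)$ has the same itinerary as $y$ at all times, so
it equals $y$ by (M3). The unstable fibres are therefore the atoms of
$\bigvee_{j\ge0}f^j\mathcal{R}$. In the same way, the stable fibres are the atoms
of $\bigvee_{j\ge0}f^{-j}\mathcal{R}$.

Since $Df$ is H\"older continuous, (M2) and (M3) imply (Y3). Then (AC) gives
(Y4), with Jacobians bounded away from zero and infinity. Hence the numbers
$m_\gamma(A)$, $\gamma\in\Gamma^u$, agree up to a constant factor.

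For almost every $x\in Q$, the disc $\gamma^u(x)$ lies in $(f^n\zeta)(x)$ for
large $n$. This atom contains only countably many of the disjoint discs of
$\Gamma^u$. The conditional measure on the unstable fibre of $x$ is thus the
normalized restriction of the one in (SRB). By (Y3), its density with respect to
$m_\gamma$ varies by a bounded factor along the fibre. In particular
$m_\gamma(Q)>0$, and the conditional measure of $A$ is comparable to
$m_\gamma(A)$. Integrating over $Q$ proves the first assertion.

Let the $\Lambda_i$ be the sets of points of $Q$ with a prescribed itinerary up
to their first return to $Q$. They are $s$-subsets, and (Y2) follows from the
description of the fibres by itineraries. The points which never return form a
$\mu$-null $s$-subset, so (Y1) follows from the first assertion. Finally, (Y5)
holds with $\nu=\mu|_Q$ by ergodicity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
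Let $\Lambda$ be a rectangle of positive measure, with its first-return tower.
Let $P$ and $\delta$ be given by Theorem \ref{visits} for the $\epsilon_0$ of
Theorem \ref{markov}. By (M4), $P$ is covered up to a null set by a finite family
$\mathcal{F}$ of rectangles of positive measure.

For $Q\in\mathcal{F}$, ergodicity gives $n_Q\ge0$ such that the $s$-subset
$Q\cap f^{-n_Q}\Lambda$ has positive measure. Let $n_0=1+\max_Qn_Q$. By Lemma
\ref{first} and the invariance of $\mu$, there is $\kappa\in]0,1[$ with the
following property. Given the itinerary up to a time $t$ at which the orbit is in
$\bigcup\mathcal{F}$, the probability of visiting $\Lambda$ during $[t,t+n_0[$ is
at least $\kappa$.

Let $\tau_1$ be the first time $t\ge0$ at which the orbit is in
$\bigcup\mathcal{F}$, and let $\tau_{i+1}$ be the first such time
$t\ge\tau_i+n_0$. These are stopping times for the itinerary. The probability
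of avoiding $\Lambda$ during all the intervals $[\tau_i,\tau_i+n_0[$, $i\le r$, is
therefore at most $(1-\kappa)^r$.

If the orbit visits $P$ at least $n/2$ times during $[0,n[$, then at least
$n/(2n_0)$ of the $\tau_i$ are smaller than $n$. For large dyadic $n$, Theorem
\ref{visits} now gives
$$
\mu\big\{x\ :\ f^tx\notin\Lambda\text{ for }0\le t<2n\big\}
\le(1-\kappa)^{n/(2n_0)}+3\sum_{j=2}^\infty\alpha_{2^jn}(\delta)\,.
$$
By Kac's formula, the left-hand side equals
$$
\sum_{k\ge2n}\mu(\Lambda\cap\{R>k\})\ \ge\ 2n\,\mu(\Lambda\cap\{R>4n\})\,.
$$
By Lemma \ref{first}, the last measure is comparable to $m(R>4n)$. This is the
required bound at $4n$. Small values of $n$ are absorbed in the constant.
\end{proof}

\section{Variance and the concentration function}\label{variance}

Devroye and Chebychev inequalities give $\alpha_n(\delta)\le D/(\delta^2n)$. With
Theorem \ref{tail} this yields $m(R>n)=\mathcal{O}(n^{-2})$, which just misses
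square-integrability. We close the gap by showing that deviations on very
different time scales contribute additively to the variance of one observable.
Only stationarity is used here.

\begin{theorem}\label{sum}
If a stationary process with values in a metric space of diameter at most $1$
satisfies Devroye inequality, then for every $\delta>0$
$$
\sum_{j=0}^\infty2^j\,\alpha_{2^j}(\delta)<\infty\,.
$$
\end{theorem}

\begin{proof}
Call a function {\em admissible} if $L_j\le1$ for all $j$. The maximum of finitely
many admissible functions is admissible. So is a sum of admissible functions of
disjoint sets of variables. Let $V(n)$ be the supremum of $\var(K)/n$ over
admissible functions of $n$ variables, so that $0\le V(n)\le D$. We claim that for
dyadic $k\le l\le N$
\begin{equation}\label{incr}
V(N)\ge V(k)+\frac{\delta^2}{128}\sum_{\substack{l\le n\le N\\ n\text{ dyadic}}}n\,\alpha_n(\delta)
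-\Oun\,\frac{Nk^2}{l^2}\,,
\end{equation}
where $\Oun$ depends only on $D$ and $\delta$.

The theorem follows from this claim. Indeed, let $a_i=\lfloor(3/2)^i\rfloor$, and
take $k=2^{a_{i-4}}$, $l=2^{a_i}$, $N=2^{a_{i+1}}$ for $i\ge4$. Since
$3/2+2(2/3)^4<2$, the error terms are summable in $i$. The partial sums of
$V(2^{a_{i+1}})-V(2^{a_{i-4}})$ telescope, and are at most $5D$.

To prove (\ref{incr}), we first build an observable which records the deviations
on the scales between $l$ and $N$. For each dyadic $n$, choose a function $K_n$ of
$n$ variables with $L_j\le1/n$ and
$\mu(K_n-\E K_n\ge\delta)\ge\alpha_n(\delta)/4$. This is possible after a change
of sign. The function
$$
\varphi_n=n\,(K_n-\E K_n-\delta/2)_+
$$
is admissible. Since $\var(K_n)\le D/n$, we have $\mu(\varphi_n>0)\le\Oun/n$ and
$\E\varphi_n\le\Oun$.

Consider the intervals $I=[in,(i+1)n[\ \subset[0,N[$ with $n\ge l$ dyadic. Let
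$\varphi_I$ be $\varphi_{|I|}$ applied to the variables with index in $I$. Define
$$
\psi=\max_{\mathcal{I}}\ \sum_{I\in\mathcal{I}}\varphi_I\,,
$$
where $\mathcal{I}$ ranges over the families of pairwise disjoint intervals of
this kind. Then $\psi$ is admissible and non-negative, and
\begin{equation}\label{psi}
\mu(\psi>0)\le\Oun\,N/l^2\,,\qquad\E\psi\le\Oun\,N/l\,.
\end{equation}

Call $I$ {\em deviant} if $\varphi_I\ge\delta|I|/2$. This has probability at least
$\alpha_{|I|}(\delta)/4$. The maximal deviant intervals are disjoint, and
$\sum_{I'\subset I}|I'|^2\le2|I|^2$ for each $I$. Hence
$$
\psi^2\ge\frac{\delta^2}{4}\sum_{I\text{ maximal deviant}}|I|^2
\ge\frac{\delta^2}{8}\sum_{I\text{ deviant}}|I|^2\,.
$$
Let $T=\delta l/4$. If some interval is deviant, then $\psi-T\ge\psi/2$. Since
there are $N/n$ intervals of length $n$, we obtain
\begin{equation}\label{gain}
\E\big((\psi-T)_+^2\big)\ge\frac{\delta^2}{128}\,N
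\sum_{\substack{l\le n\le N\\ n\text{ dyadic}}}n\,\alpha_n(\delta)\,.
\end{equation}

We now add the scale $k$. Let $K$ be an admissible function of $k$ variables with
$\E K=0$, so that $|K|\le k$. Let $K^{(i)}$ be $K$ applied to the variables with
index in $[ik,(i+1)k[$. For signs $\sigma_i=\pm1$, set
$$
S=\sum_{0\le i<N/k}\sigma_iK^{(i)}\,,\qquad F=\max(S,\psi-T)\,.
$$
The function $F$ is admissible for every choice of signs. It equals $S$ on
$\{\psi=0,\ S\ge-T\}$, and $F\ge\psi-T>0$ on $\{\psi>T\}$. These two sets are
disjoint, so
$$
F^2\ge S^2+(\psi-T)_+^2-S^2\one_{\{\psi>0\}}-S^2\one_{\{S<-T\}}\,.
$$
We also have $0\le F-S\le\psi+|S|\one_{\{S<-T\}}$ and $\E S=0$, which give
$$
(\E F)^2\le2(\E\psi)^2+2\,\E\big(S^2\one_{\{S<-T\}}\big)\,.
$$
Since $\var(F)\le NV(N)$, it follows that
$$
NV(N)\ge\E(S^2)+\E\big((\psi-T)_+^2\big)-\E\big(S^2\one_{\{\psi>0\}}\big)
-\frac{3\,\E(S^4)}{T^2}-2(\E\psi)^2\,.
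$$
We average this inequality over independent uniform signs. The average of
$\E(S^2)$ is $N\var(K)/k$. For each fixed sample, the averages of $S^2$ and $S^4$
are at most $Nk$ and $3(Nk)^2$. Therefore
$$
V(N)\ge\frac{\var(K)}{k}+\frac{\E\big((\psi-T)_+^2\big)}{N}
-k\,\mu(\psi>0)-\frac{9Nk^2}{T^2}-\frac{2(\E\psi)^2}{N}\,\cdot
$$
Using (\ref{psi}) and (\ref{gain}), and taking the supremum over $K$, we get
(\ref{incr}).
\end{proof}

\section{Functional correlations}\label{func}

\begin{proposition}\label{fcb}
If functional correlations decay at rate $n^{-\gamma}$, then
$\alpha_n(\delta)=\mathcal{O}(n^{-\gamma})$ for every $\delta>0$.
\end{proposition}

\begin{proof}
Let $0<\delta<1/2$, and let $K$ be a function on $M^n$ with $L_j\le1/n$. Its
oscillation is at most $1$. Let $r\le\delta n/2$ be a positive integer. Cut
$[0,n[$ into $r$ intervals of length $\lfloor n/r\rfloor$ and a remainder. In each
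interval keep the block formed by the first
$k=\lfloor n/r\rfloor-\lceil\delta n/r\rceil$ variables. Freeze all the other
variables at some point of $M$. This defines a function $K'$ with
$|K-K'|\le2\delta$.

Denote by ${\mathbb P}^*$ the law under which the $r$ blocks are independent
orbit segments, and by $\E^*$ its expectation. Under this law, $K'-\E^*K'$ is a
sum of $r$ martingale differences $Y_i$. Given the previous blocks, $rY_i$ is a
centred function of the $i$-th block with Lipschitz constants at most
$r/n\le1/k$. Hence $|rY_i|\le1$, and the conditional probability that
$|rY_i|\ge\delta$ is at most $\alpha_k(\delta)$. If this event occurs for at most
$\delta r$ indices, then $|K'-\E^*K'|\le2\delta$. Together with Azuma's
inequality, this gives
$$
{\mathbb P}^*\big(|K'-\E^*K'|>3\delta\big)\le
\min\big(2e^{-\delta^2r},\ 2^r\alpha_k(\delta)^{\delta r}\big)\,.
$$

Let $H:{\mathbb R}\to[0,1]$ be $\delta^{-1}$-Lipschitz, equal to $0$ on
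$[-3\delta,3\delta]$ and to $1$ outside $]-4\delta,4\delta[$. We apply the
hypothesis $r-1$ times to $H(K'-\E^*K')$, detaching one block at a time. This
shows that $\mu(|K-\E^*K'|\ge6\delta)$ is at most
$$
\rho=\min\big(2e^{-\delta^2r},\ 2^r\alpha_k(\delta)^{\delta r}\big)
+C_\delta\,r^{1+\gamma}n^{-\gamma}\,.
$$
If $\rho\le\delta$, then $|\E K-\E^*K'|\le7\delta$, and so
$\alpha_n(13\delta)\le\rho$.

We first take $r=\lceil\gamma\delta^{-2}\log n\rceil$. This gives
$\alpha_n(\delta')=\mathcal{O}(n^{-\gamma/2})$ for every $\delta'>0$. We then take
$r=\lceil2/\delta\rceil$ and insert this bound in the second term of the minimum.
The result follows.
\end{proof}

\section{The characterization and its consequences}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (i)$\Rightarrow$(ii) is Theorem \ref{sum} in case (a), Markov's
inequality in cases (b) and (c), and Proposition \ref{fcb} in case (d).

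Assume (ii), and consider the tower of Theorem \ref{tail}. In cases (b), (c) and
(d), the bound on $m(R>n)$ follows for dyadic $n$, and then for all $n$ by
monotonicity. In case (a) we have
$$
\sum_{i\ge0}4^i\,m(R>2^i)\le\Oun+C\sum_{i\ge0}\sum_{j\ge i}2^i\alpha_{2^j}(\delta)
\le\Oun+2C\sum_{j\ge0}2^j\alpha_{2^j}(\delta)<\infty\,,
$$
which means that $R$ is square-integrable.

We check that the tower is aperiodic. Let $q\ge1$ and let $\phi$ be Lipschitz.
By (ii), the averages $N^{-1}\sum_{0\le qj<N}\phi\circ f^{qj}$ converge in
probability to a constant along dyadic $N$. By the mean ergodic theorem, $f^q$ is
ergodic. If some $q>1$ divided all first return times, the $f^q$-invariant set
$\bigcup_{j\in\Z}f^{qj}\Lambda$ would have positive measure and be disjoint from
its image under $f$. This is impossible, so (iii) holds.

Finally, (iii)$\Rightarrow$(i) is proved in \cite{CG} for (a) and (c), and in
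\cite{GM} for (b). The statements, and the passage to our setting, are recalled in
Appendix \ref{twosided}. For (d) it is \cite[Theorem 2.3 and Lemma 3.6]{FV}: a map
modelled by an aperiodic two-sided Young tower with tail
$\mathcal{O}(n^{-1-\gamma})$ satisfies the functional correlation bound with rate
$n^{-\gamma}$. That result is stated for separately dynamically H\"older
functions. These include separately Lipschitz functions, by (Y2) and the
contraction along discs.
\end{proof}

Every result known for Young towers now becomes a consequence of the
corresponding concentration inequality. We give two examples.

\begin{corollary}\label{clt}
Assume Hypothesis \ref{hyp}. If Devroye inequality holds, then every H\"older
observable satisfies the central limit theorem and the weak invariance principle,
possibly with zero variance. If the Gaussian inequality holds, then correlations
of H\"older observables decay exponentially.
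\end{corollary}

\begin{proof}
These conclusions hold for towers with square-integrable return time \cite{MV}
and for aperiodic towers with exponential tail \cite{young}, respectively.
\end{proof}

The concentration function depends on the distance only through uniform
continuity. This has the following consequence.

\begin{corollary}
Assume Hypothesis \ref{hyp}. Let $T$ be a continuous map of a compact metric space
$Y$ preserving a probability measure $\nu$. Let $\pi:Y\to M$ be continuous, with
$\pi\circ T=f\circ\pi$ and $\pi_*\nu=\mu$. If $(T,\nu)$ satisfies Devroye
inequality, a moment inequality of order $p>2$, or the Gaussian inequality, then
so does $(f,\mu)$, and $\mu$ is modelled by a Young tower with the corresponding
tail.
\end{corollary}

\begin{proof}
We may assume that $Y$ has diameter at most $1$. Given $\delta>0$, there is $C$
such that $\dist(\pi y,\pi z)\le\delta+C\dist(y,z)$ for all $y,z$. Let $K$ be a
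function on $M^n$ with $L_j\le1/n$, and put
$$
\tilde K(y_0,\ldots,y_{n-1})=\inf_{z\in Y^n}
\Big(K(\pi z_0,\ldots,\pi z_{n-1})+\frac Cn\sum_j\dist(y_j,z_j)\Big)\,.
$$
This function has Lipschitz constants at most $C/n$, and
$K\circ\pi-\delta\le\tilde K\le K\circ\pi$. Hence
$\alpha_n^f(2\delta)\le\alpha_n^T(\delta/C)$. The proof of
(i)$\Rightarrow$(ii) applies to $T$. So property (ii) holds for $f$, and we
conclude by Theorem \ref{main}.
\end{proof}

In particular, for hyperbolic SRB measures the existence of an aperiodic Young
tower with one of these tails is invariant under measure-preserving topological
conjugacy, whatever the modulus of continuity of the conjugacy.

\bigskip

\noindent{\bf Remarks}. The SRB property cannot be dropped from Corollary
\ref{clt}. The ferromagnetic Ising chain with couplings $|i-j|^{-3}$ satisfies the
Gaussian inequality at high temperature \cite{kul}. By Griffiths' inequality, its
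correlations are bounded below by a multiple of $n^{-3}$. Transported to a
horseshoe, it gives a hyperbolic measure which satisfies the Gaussian inequality
and is not exponentially mixing.

We have not treated maps with singularities, such as billiards or Lozi maps.
We also do not claim that a rate of decay for ordinary pair correlations implies
a corresponding tail.

\appendix

\section{About products of matrices}\label{products}

We prove here the quantitative form of Oseledets' argument used in Section
\ref{pesin}. Let $T_0,T_1,\ldots$ be composable invertible linear maps between
$d$-dimensional Euclidean spaces, with $\|T_i\|\le e^B$. Write
$A_{k,n}=T_{n-1}\cdots T_k$ and $A_n=A_{0,n}$. Let $U_n$ be the span of the first
$u$ right singular vectors of $A_n$, and let $\Pi_n$ be the orthogonal projection
onto $U_n^\perp$.

\begin{lemma}\label{matrices}
Let $w_n=w_0+\epsilon n$, where $w_0\ge0$ and $0<\epsilon\le\lambda/10$. Assume
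that for all $n\ge1$, all $0\le k\le n$ and all $j$
$$
\log\|\wedge^jA_{k,n}\|\le h_j(n-k)+w_n\,,\qquad
\log\|\wedge^uA_n\|\ge hn-w_n\,.
$$
Then for all $n\ge k\ge1$
$$
\|A_k\Pi_n\|\le C\,e^{5w_0}e^{-(\lambda-5\epsilon)k}\,,
$$
where $C$ depends only on $B$ and $\lambda$.
\end{lemma}

\begin{proof}
The norm of $A_n\Pi_n$ is the $(u+1)$-th singular value of $A_n$, so
\begin{equation}\label{sing}
\|A_n\Pi_n\|=\frac{\|\wedge^{u+1}A_n\|}{\|\wedge^uA_n\|}\le e^{-\lambda n+2w_n}\,.
\end{equation}
Let $1\le k\le n$. The Jacobian of $A_{k,n}$ on $A_kU_n$ is at least
$$
\|\wedge^uA_n\|\,/\,\|\wedge^uA_k\|\ge e^{h(n-k)-2w_n}\,.
$$
Dividing by $\|\wedge^{u-1}A_{k,n}\|$, we see that the smallest singular value of
$A_{k,n}$ on this space is at least $e^{\lambda_u(n-k)-3w_n}$. In particular
\begin{equation}\label{back}
|A_kz|\le e^{3w_n}|A_nz|\qquad(z\in U_n)\,.
\end{equation}
For a unit vector $v$, write $\Pi_{n+1}v=\Pi_n\Pi_{n+1}v+z$ with $z\in U_n$. The
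images of the two terms under $A_n$ are orthogonal. Hence
$$
|A_nz|\le|A_n\Pi_{n+1}v|\le\|T_n^{-1}\|\,\|A_{n+1}\Pi_{n+1}\|\,.
$$
With $B$ chosen, as in Section \ref{lyap}, so that also $\|T_i^{-1}\|\le e^B$ for
all $i$, we deduce from (\ref{sing}) and (\ref{back}) that
$$
\|A_k\Pi_{n+1}\|\le\|A_k\Pi_n\|+e^{B-\lambda(n+1)+5w_{n+1}}\,.
$$
We sum these inequalities from $n=k$ on, and bound $\|A_k\Pi_k\|$ by
(\ref{sing}).
\end{proof}

Both bounds $\|T_i^{\pm1}\|\le e^B$ are thus assumed in the lemma. They hold in
our two applications, where the $T_i$ are derivatives of $f$ or of $f^{-1}$.

\section{On two-sided towers}\label{twosided}

Consider an aperiodic tower as in Definition \ref{tower}. Its quotient along
stable fibres is an expanding Young tower, with partition indexed by
$\mathcal{A}=\{(i,l):0\le l<R_i\}$. By (Y3) and (Y4), the logarithm of its Jacobian
is H\"older continuous with respect to the separation time \cite{young}. Distinct
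elements of the partition are at distance $1$. For separately Lipschitz functions
on such a tower, the following is known.
\begin{itemize}
\item An exponential tail implies the Gaussian inequality \cite{CG}.
\item If $R\in L^q$ with $q\ge2$, the moment inequality of order $2q-2$ holds
\cite{CG}. For $q=2$ this is Devroye inequality.
\item If $m(R>n)=\mathcal{O}(n^{-q})$ with $q>2$, the moment inequality of order
$2q-2$ holds \cite[Theorem 1.9]{GM}.
\end{itemize}
The invertible case is also discussed in these papers. For completeness we give a
short reduction to the statements above.

A point of the natural extension of the tower has an itinerary
$\omega\in\mathcal{A}^\Z$ and projects to a point $x\in M$ with law $\mu$.
Suppose that two itineraries $\omega,\omega'$ agree on $[-k,k]$. Let $-a\le-k$ be
the last time up to $-k$ at which the orbits are in the base, and let $b>k$ be the
first such time after $k$. Let $y,y'\in\Lambda$ be their positions at time $-a$,
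and put $z=\gamma^s(y)\cap\gamma^u(y')$. By (Y2), the points $f^{a+b}z$ and
$f^{a+b}y'$ lie in one unstable fibre. The projections $x=f^ay$ and $x'=f^ay'$
therefore satisfy $\dist(x,x')\le C\theta^a+C\theta^b\le2C\theta^k$.

Let $K$ be a function on $M^n$ with $\eta$-H\"older constants $L_j$. By the last
estimate, $K(x,\ldots,f^{n-1}x)$ is a function $\hat K(\omega)$, and
$$
|\hat K(\omega)-\hat K(\omega')|\le\sum_{i\in\Z}\hat L_i\,\one_{\{\omega_i\ne\omega_i'\}}\,,
\qquad\hat L_i=\Oun\sum_j\theta^{\eta|i-j|}L_j\,.
$$
The sequence $(\hat L_i)$ is summable, and $\sum_i\hat L_i^2\le\Oun\sum_jL_j^2$.
By McShane's formula, $\hat K$ extends to all of $\mathcal{A}^\Z$ with the same
bound. Freezing the coordinates with $|i|>N$ approximates it uniformly as
$N\to\infty$. After a shift of indices, each approximation is a separately
Lipschitz observable of the quotient tower, with constants $\hat L_i$. The three
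statements above therefore hold for $(f,\mu)$ and for every $\eta\in]0,1]$.

\end{document}
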